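\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\alph*), itemsep=0pt, topsep=0pt}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\sC}{\mathscr C}
\newcommand{\sD}{\mathsf D}
\newcommand{\tA}{\widetilde A}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
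\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{questionA}[theoremA]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Tensor modules and Lie algebras with finitely many orbits]{On Noetherianity of tensor modules and homology of Lie algebras with finitely many orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Feigin, Kanel-Belov and Khoroshkin: on any smooth affine variety, a tensor product of $r$ modules of tensor fields is Noetherian over every Lie algebra of vector fields of finite codimension. Each submodule is obtained from finitely many vectors by operators of PBW degree at most $r$, and this bound is optimal. The theorem holds for Lie algebroids, Poisson algebras and Lie algebras of Cartan type, on possibly singular varieties, whenever the number of orbits is finite. Over $\mathbb C$ this condition is also necessary.
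As corollaries, we extend Gelfand's finiteness conjecture to the open subalgebras of all four Cartan series, and we show that the Lie algebra of vector fields on a smooth affine variety is finitely presented and of type $FP_\infty$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\setcounter{section}{-1}
\section{Introduction}

This paper settles a conjecture of Feigin, Kanel-Belov and Khoroshkin~\cite{FKK} and identifies the geometric condition behind it.
The ground field $\Bbbk$ has characteristic zero. Let $X$ be a smooth affine variety of dimension $n$, let $\Vect(X)$ be its Lie algebra of vector fields, and let $\cT_\lambda$ be the module of tensor fields attached to a finite-dimensional $\mathrm{GL}_n$-module $V_\lambda$. We write $\cF^pU(\fh)$ for the PBW filtration of an enveloping algebra.

The main theorem of~\cite{FKK} concerns $X=\bA^n$. It says that a tensor product of $r$ modules $\cT_\lambda$ is Noetherian over any subalgebra $\fh$ of finite codimension, and that every submodule has the form $\cF^{2nr}U(\fh)\cdot S$ with $S$ finite. The same paper treats the full Witt algebra, and conjectures Noetherianity and finiteness of homology for every $X$. We prove both parts of the conjecture and find the exact PBW degree.

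\begin{theoremA}(Corollary~\ref{cor:conj})\label{A}
Let $X$ be a smooth affine variety and $\fh\subset\Vect(X)$ a Lie subalgebra of finite codimension. Then $\cT_{\lambda_1}\otimes\ldots\otimes\cT_{\lambda_r}$ is a Noetherian $\fh$-module, and $\dim H_p(\fh;\Bbbk)<\infty$ for all $p$.

Moreover, every submodule equals $\cF^{r}U(\fh)\cdot S$ for a finite set $S$. If all the factors are infinite-dimensional, $r$ cannot be replaced by $r-1$.
\end{theoremA}

Neither the smoothness of $X$ nor the presence of all vector fields is essential. We call a Lie algebra acting on an affine scheme \emph{local} if it is parametrized, through differential operators, by the sections of a coherent sheaf. Its \emph{tensor modules} are the equivariant coherent sheaves on which the action depends differentially on the parameter (Definition~\ref{def:local}). Examples of local Lie algebras are Lie algebroids, Poisson algebras, and the Lie algebras of Hamiltonian, contact and exact divergence-free vector fields. Our main result is the following criterion.

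\begin{theoremA}(Theorems~\ref{thm:main} and~\ref{thm:converse})\label{B}
Let $\fg$ be a local Lie algebra on an affine scheme of finite type.
\begin{enumerate}
\item Suppose that $\fg$ has finitely many orbits, and let $\fh\subset\fg$ be a subalgebra of finite codimension. Then every $\fh$-submodule of a tensor product of $r$ tensor modules equals $\cF^rU(\fh)\cdot S$ for a finite set $S$.
\item Suppose that $\fg$ does not have finitely many orbits, and that $\Bbbk$ is algebraically closed and uncountable. Then some tensor module is not finitely generated over $\fg$.
\end{enumerate}
\end{theoremA}

The conjecture of Gelfand~\cite{Ge} proved in~\cite{FKK} is about subalgebras of the Lie algebra $W_n$ of all formal vector fields. Theorem~\ref{B} gives the same conclusion for the other three series of Cartan.

\begin{theoremA}(Corollary~\ref{cor:cartan})\label{C}
Let $\widehat\fh$ be an open subalgebra of the Lie algebra of all, divergence-free, Hamiltonian or contact formal vector fields. Then the continuous cohomology $H^p_c(\widehat\fh;\Bbbk)$ is finite-dimensional for every $p$.
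\end{theoremA}

Over $\mathbb C$ these series exhaust the infinite-dimensional simple linearly compact Lie algebras~\cite{Gu}. For $W_n$ and for the full contact algebra the statement is classical, because their gradings are inner~\cite{Fu}. The study of the Hamiltonian case goes back to Gelfand, Kalinin and Fuchs~\cite{GKF}, and finite-dimensionality for Hamiltonian vector fields on the plane is due to Fuchs~\cite{Fu85}. We know of no earlier result covering all degrees for Hamiltonian or divergence-free vector fields in higher dimensions.

The singular case of Theorem~\ref{B} has consequences for smooth varieties too. Bouaziz~\cite{Bo} recently proved that $\Vect(X)$ is finitely generated, using a filtration by the order of pole at infinity. The associated graded Lie algebra lives on a singular cone and has finitely many orbits there. This leads to the following strengthening.

\begin{theoremA}(Theorem~\ref{thm:FP})\label{D}
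Let $X$ be a smooth affine variety over an algebraically closed field. Then $\Vect(X)$ and all its subalgebras of finite codimension are finitely presented and of type $FP_\infty$.
\end{theoremA}

Several other special cases were known. Petukhov and Sierra~\cite{PS} proved Noetherianity of the symmetric square of the positive Witt algebra. Sam, Snowden and Tosteson~\cite{SST} proved it for polynomial representations of vector fields on $\bA^n$. Hennion and Kapranov~\cite{HK} determined the cohomology of the whole algebra $\Vect(X)$, which gives the homological part of Theorem~\ref{A} in codimension zero. Type $FP_\infty$ for graded subalgebras of finite codimension in $\Vect(\bA^1)$ is noted by Mathieu in~\cite[Corollary~4]{Ma}. Etingof and Schedler~\cite{ES1,ES2} showed that the coinvariants of $\cO(X)$ are finite-dimensional when there are finitely many orbits. Both this hypothesis and its use through holonomic $D$-modules come from their work.

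The argument of~\cite{FKK} finds multiplication operators in the image of the enveloping algebra when $n=1$, and then treats the coordinates of $\bA^n$ separately. A general variety has no such splitting. We use instead the fact that sums of images of differential operators satisfy the ascending chain condition, because the Weyl algebra is Noetherian. This costs one element of the Lie algebra per tensor factor, which explains the bound $r$. From~\cite{FKK} we take the elements $\Psi(G)$ vanishing to high order on the diagonals, the induction through the Artin--Rees lemma, and the passage from Noetherianity to homology. Replacing differential operators by maps of induced $D$-modules is standard~\cite{Sa}, and the bimodules of Section~\ref{sec:one} are close to modules over Lie$^*$ algebras~\cite{BD} and Lie pseudoalgebras~\cite{BDK}. The term ``local'' is borrowed from Kirillov~\cite{Ki}, whose notion is narrower.

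One result of~\cite{FKK} that we do not generalize is the rationality of Hilbert series.

\begin{questionA}
In the situation of Theorem~\ref{B}(a), suppose that the coordinate ring is positively graded and that all the data are graded. Does every graded submodule have a rational Hilbert series?
\end{questionA}

\subsection{Structure of the paper}
Section~\ref{sec:def} contains the definitions and the facts about $D$-modules that we quote. In Section~\ref{sec:one} we break a single tensor module into elementary pieces. Section~\ref{sec:main} treats tensor products of these pieces and proves Theorem~\ref{B}(a). Section~\ref{sec:sharp} shows that the bound and the hypothesis are sharp. Theorems~\ref{A}, \ref{C} and~\ref{D} are deduced in Section~\ref{sec:app}.

\section{Local Lie Algebras and Tensor Modules}\label{sec:def}

Throughout, $A$ is a finitely generated commutative $\Bbbk$-algebra and $X=\Spec A$. We fix a surjection $\tA=\Bbbk[t_1,\ldots,t_n]\to A$, that is, an embedding $X\subset\bA^n$. Unadorned tensor products are over $\Bbbk$.

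\subsection{General framework}
Let $\iota:A\to C$ be a homomorphism of commutative algebras, $E$ an $A$-module and $F$ a $C$-module. Then $\Hom_\Bbbk(E,F)$ is an $A\otimes C$-module. An element $\phi$ of it is a \emph{differential operator along $\iota$} of order at most $c$ if it is killed by the $(c+1)$-st power of the kernel of $A\otimes C\to C$. We omit $\iota$ when it is clear. Differential operators are closed under compositions and tensor products, and they extend uniquely to localizations. If $E$ is finitely generated, so is the $C$-module generated by $\phi(E)$. If $\phi$ has order at most $c$, then for every ideal $\mathfrak a\subset A$
\begin{equation}\label{eq:order}
\phi(\mathfrak a^{c+1}E)\subset\iota(\mathfrak a)\cdot\phi(E).
\end{equation}

\begin{lemma}\label{lem:indep}
Let $C$ be a domain, $Q$ a torsion-free $C$-module, and $\iota_1,\ldots,\iota_s:A\to C$ distinct homomorphisms with infinite-dimensional images. Let $\beta_j:E\to Q$ be a differential operator along $\iota_j$. If $\sum_j\beta_j$ has finite-dimensional image, then all $\beta_j$ vanish.
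\end{lemma}
\begin{proof}
Let $\fp_l\subset A\otimes C$ be the prime ideal attached to $\iota_l$, and suppose that $\beta_j\ne0$. Choose $a\in A\otimes C$ with $a\beta_j\neq0$ and $\fp_ja\beta_j=0$. No $\fp_l$ with $l\neq j$ lies in $\fp_j$, so some $b\notin\fp_j$ kills all $\beta_l$ with $l\ne j$. The operator $ab\sum_l\beta_l=ab\beta_j$ is $A$-linear and has finite-dimensional image. It is nonzero, because $b$ acts on $a\beta_j$ as a nonzero element of $C$. But then its image contains the infinite-dimensional space $\iota_j(A)q$ for some $q\ne0$.
\end{proof}

\begin{definition}\label{def:local}
Let $\fg$ be a Lie algebra acting on $A$ by derivations, and let $\rho:P\to\fg$ be a $\Bbbk$-linear surjection from a finitely generated $A$-module. A \emph{tensor module} is a finitely generated $A$-module $E$ with an action of $\fg$ such that
\begin{enumerate}[label=(\roman*)]
\item $\xi(ae)=\xi(a)e+a\,\xi e$ for $\xi\in\fg$, $a\in A$, $e\in E$;
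\item for each $e\in E$ the map $P\to E$, $p\mapsto\rho(p)e$, is a differential operator.
\end{enumerate}
We call $\fg$ a \emph{local Lie algebra} on $X$ if $A$ is a tensor module, and $P$ has a structure of a tensor module for which $\rho$ is a homomorphism onto the adjoint module.
\end{definition}

\begin{example}\label{ex}
\begin{enumerate}
\item A Lie algebroid (Lie--Rinehart algebra) $\fg$ which is finitely generated as an $A$-module is local, with $P=\fg$. This includes $\Der(A)$.
\item A Poisson algebra $A$ is local, with $P=\fg=A$.
\item On a smooth $X$ with a symplectic form, a contact structure or a volume form, the Lie algebras of Hamiltonian, contact or exact divergence-free vector fields are local. Here $P$ is, respectively, $A$, the quotient of $\Vect(X)$ by the contact distribution, or the module of forms of degree $\dim X-2$.
\end{enumerate}
For smooth $X$, the modules $\cT_\lambda$ with the Lie derivative are tensor modules over $\Vect(X)$ and over the algebras in (c).
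\end{example}

From now on $\fg$ is a local Lie algebra. Let $I_\Delta\subset A\otimes A$ be the ideal of the diagonal.

\begin{lemma}\label{lem:tensor}
Let $E$ and $F$ be tensor modules.
\begin{enumerate}
\item The action $P\otimes E\to E$ is a differential operator along the multiplication $A\otimes A\to A$.
\item The $\fg$-stable $A$-submodules of $E$ and the quotients by them are tensor modules. So are $E\oplus F$, $E\otimes_AF$, $\Hom_A(E,F)$, and $(E\otimes F)/I_\Delta^c(E\otimes F)$ with $A$ acting on the first factor.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By the Leibniz rule, a bound for the order of $p\mapsto\rho(p)e$ that holds for generators of the module $E$ and of the algebra $A$ holds for all $e$. The order in the variable $e$ is at most one.

(b) The Leibniz rule is clear in all cases, and (ii) follows from the formulas for the action. For the last module, note that the identity map between its two $A$-module structures is a differential operator.
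\end{proof}

\subsection{Orbits}
Let $\Bbbk$ be algebraically closed. For a closed point $x\in X$ let $\fg(x)\subset T_xX$ be the space of values of $\fg$ at $x$. An \emph{orbit} is a smooth irreducible locally closed subvariety $O$ with $\fg(x)=T_xO$ for all $x\in O$. We say that $\fg$ has \emph{finitely many orbits} if $X$ is a finite disjoint union of orbits, and then ``orbit'' always means a member of this decomposition. Over a general field the condition is imposed after extension to $\overline\Bbbk$.

A closed subset is \emph{invariant} if its ideal is $\fg$-stable. Derivations that preserve an ideal also preserve its minimal primes~\cite{Se}. Hence the support of a tensor module is invariant, and so are its irreducible components. We also use the following observation:
\begin{equation}\label{eq:trans}
\parbox{0.84\textwidth}{if some vector fields on an irreducible variety span the tangent space at a smooth point $y$, then no nonzero ideal stable under them vanishes at $y$.}
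\end{equation}
Indeed, one of the fields lowers the order at $y$ of any given nonzero function vanishing there. So when there are finitely many orbits, the invariant closed subsets are exactly the closed unions of orbits. In particular, $\overline O$ and $\partial O=\overline O\setminus O$ are invariant.

\begin{lemma}\label{lem:interp}
For every subspace $\mathfrak v\subset\fg$ of finite codimension there is a finite set $\Sigma\subset X$ such that $\mathfrak v\to\bigoplus_j\fg(x_j)$ is surjective for all distinct $x_1,\ldots,x_r\notin\Sigma$.
\end{lemma}
\begin{proof}
By~\eqref{eq:order}, the map $P\to\fg(x)$ vanishes on $\mathfrak m_x^cP$ for large $c$. By the Chinese remainder theorem, $\fg\to\bigoplus_j\fg(x_j)$ is surjective for any distinct points. Thus $\bigoplus_{x\in X}\fg(x)^*$ embeds in $\fg^*$. Its elements that vanish on $\mathfrak v$ form a finite-dimensional space, so they involve only a finite set $\Sigma$ of points.
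\end{proof}

\subsection{Recollections on $D$-modules}\label{sec:D}
All $D$-modules are right modules unless we say otherwise. Let $D$ be the Weyl algebra of differential operators on $\tA$. For a smooth irreducible affine variety $V$, let $D_V$ be its ring of differential operators. We use four standard facts.
\begin{enumerate}[label=(D\arabic*)]
\item $D_V$ is a left and right Noetherian domain, flat over $\cO(V)$. A finitely generated $D_V$-module has a rank, and its quotient by the torsion submodule embeds in a free module of finite rank~\cite[\S3.4]{MR}. For an $\cO(V)$-module $E$ we have $\Diff(\cO(V),E)=E\otimes_{\cO(V)}D_V$. If $E$ is finitely generated, the $D_V$-linear maps from this module to $D_V$ are the compositions with differential operators $E\to\cO(V)$.
\item (Kashiwara; \cite[Theorem~1.6.1]{HTT}.) Let $Y\subset\bA^n$ be closed with ideal $I_Y$, and let $V=Y\cap\{w\neq0\}$ be smooth and irreducible. Taking the elements killed by $I_Y$ is an equivalence from $D[w^{-1}]$-modules supported on $V$ to $D_V$-modules. It preserves finite generation and holonomicity in both directions.
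\item (Gabber~\cite{Ga}.) The ideal of each irreducible component of the characteristic variety of a finitely generated $D_V$-module is closed under the Poisson bracket.
\item (Bernstein; \cite[Theorem~3.2.3]{HTT}.) Direct images preserve holonomicity. In particular, this holds for open embeddings, and the spaces
$$H_i(\cT):=\operatorname{Tor}_i^D(\cT,\tA)$$
are finite-dimensional for every holonomic $D$-module $\cT$.
\end{enumerate}
The spaces $H_i(\cT)$ are the Koszul homology of $\partial_1,\ldots,\partial_n$ acting on $\cT$, so they vanish for $i>n$.

\section{The structure of a single tensor module}\label{sec:one}

In this section $\Bbbk$ is algebraically closed and $\fg$ has finitely many orbits. A \emph{Serre class} of modules is a class closed under subquotients and extensions. Let $\sC_m$ be the Serre class of $\fg$-modules generated by the finite-dimensional modules and the tensor modules whose support has dimension at most $m$. Our aim is to find convenient generators of $\sC_m$ modulo $\sC_{m-1}$ (Proposition~\ref{prp:elem}).

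\subsection{Bimodules}
For a tensor module $E$ put
$$\sD(E):=\Diff(\tA,E)=E\otimes_{\tA}D.$$
This is a Noetherian $D$-module, and $\fg$ acts on it $D$-linearly by composition on the left. If $\tilde\xi$ is any derivation of $\tA$ lifting the action of $\xi\in\fg$ on $A$, then
\begin{equation}\label{eq:left}
\xi(e\otimes d)=\xi e\otimes d+e\otimes\tilde\xi d=\xi e\otimes d+\sum_i\xi(t_i)e\otimes\partial_id .
\end{equation}
By a \emph{bimodule} we mean a subquotient of some $\sD(E)$ with respect to both actions. We regard bimodules as $\tA$-modules through right multiplication. By~\eqref{eq:left}, the map $p\mapsto\rho(p)u$ is a differential operator for every element $u$ of a bimodule. The spaces $H_i(\cT)$ of a bimodule are $\fg$-modules, and
\begin{equation}\label{eq:acyclic}
H_0(\sD(E))=E,\qquad H_i(\sD(E))=0\quad(i>0).
\end{equation}

\begin{lemma}\label{lem:lattice}
The support $Z$ of a bimodule $\cT$ is invariant. There is an $\tA$-submodule $F\subset\cT$, killed by $I_Z$, which is a tensor module for the action $\ad_\xi u=\xi u-u\tilde\xi$ and has the following property: the multiplication $\sD(F)\to\cT$ is a map of bimodules whose cokernel is supported on the singular locus of $Z$.
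\end{lemma}
\begin{proof}
The order filtration of $\sD(E)$ induces a filtration of $\cT$ by finitely generated $\tA$-modules $\cT_{\le c}$. By~\eqref{eq:left} it is preserved by $\ad_\xi$, and
$$\ad_\xi(ud)=(\ad_\xi u)d+u[\tilde\xi,d]\qquad(d\in D).$$
So the annihilator of $\cT_{\le c}$ in $\tA$ is stable under $\tilde\xi$. For large $c$ its zero set is $Z$, which is therefore invariant.

Put $F=\{u\in\cT_{\le c}\mid uI_Z=0\}$. It is stable under $\ad_\xi$, and on it
$$\ad_\xi u=\xi u-\sum_i\bigl(u\,\xi(t_i)\bigr)\partial_i .$$
This expression does not depend on the lift $\tilde\xi$, so it defines an action of $\fg$. It is also differential in $p$ for $\xi=\rho(p)$. Thus $F$ is a tensor module, and $\sD(F)\to\cT$ commutes with $\fg$ by~\eqref{eq:left}. By (D2), the elements killed by $I_Z$ generate $\cT$ near every smooth point of $Z$. Since $\cT$ is Noetherian, for large $c$ the set $F$ generates the same $D$-submodule as all these elements.
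\end{proof}

\begin{lemma}\label{lem:small}
If the support of a bimodule $\cT$ has dimension at most $m$, then $H_i(\cT)\in\sC_m$ for all $i$.
\end{lemma}
\begin{proof}
We use induction on $m$ and, for fixed $m$, on $i$. Let $\cK$ and $\cT'$ be the kernel and the image of the map $\sD(F)\to\cT$. The support of $\cT/\cT'$ has dimension less than $m$, so it suffices to treat $\cT'$. By~\eqref{eq:acyclic}, $H_0(\cT')$ is a quotient of $F$, and $H_i(\cT')$ embeds in $H_{i-1}(\cK)$ for $i\geq1$.
\end{proof}

\subsection{Bimodules of rank zero}
Until the end of the section we fix an orbit $O$ of dimension $m\geq1$ and put $Y=\overline O$. We also fix a nonempty affine open subset $V=Y\cap\{w\neq0\}$ contained in $O$. For a bimodule $\cT$ supported on $Y$ let
$$\cT^\circ=\{u\in\cT[w^{-1}]\mid uI_Y=0\}.$$
This is a finitely generated $D_V$-module with a commuting action of $\fg$. By (D2) the functor $\cT\mapsto\cT^\circ$ is exact, and every $\fg$-stable submodule of $\cT^\circ$ comes from a sub-bimodule of $\cT$. If $E$ is an $\cO(Y)$-module with restriction $E_V$ to $V$, then $\sD(E)^\circ=\Diff(\cO(V),E_V)$. The \emph{rank} of $\cT$ is the rank of $\cT^\circ$ over $D_V$. It does not depend on $V$.

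The next lemma is the reason why no classification of local Lie algebras or of their modules is needed.

\begin{lemma}\label{lem:rank0}
Let $\cT$ be a bimodule supported on $Y$, of rank zero. Then $\cT^\circ$ is finitely generated over $\cO(V)$, the Lie algebra $\fg$ acts on it by zero, and $H_i(\cT)\in\sC_{m-1}$ for all $i$.
\end{lemma}
\begin{proof}
First, we show that the characteristic variety of $\cT^\circ$ lies in the zero section. Let $\fp\subset\cO(T^*V)$ be the ideal of one of its components. It is nonzero because $\cT^\circ$ is a torsion module. Write $s_\xi\in\cO(T^*V)$ for the symbol of the vector field $\xi$. With $F$ as in Lemma~\ref{lem:lattice}, the good filtration of $\cT^\circ$ generated by $F$ is stable under all $\ad_\xi$. Hence the annihilator of $\gr\cT^\circ$ is stable under $\{s_\xi,\cdot\}$, and so is its minimal prime $\fp$. By~\eqref{eq:trans}, $\fp\cap\cO(V)=0$.

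Take a nonzero homogeneous $h\in\fp$ of least degree. This degree is positive, so $\{h,a\}\ne0$ for some $a\in A$. By minimality, $\{h,a\}\notin\fp$. By (D3), $\{h,\cdot\}$ induces a derivation $\nu$ of the domain $C=\cO(T^*V)/\fp$. It satisfies $\nu(a)\ne0$ and $\nu(s_\xi)=0$ for all $\xi$. The map
$$\theta:P\to C,\qquad\theta(p)=s_{\rho(p)},$$
is a differential operator, and $\nu\theta=0$. Put $\theta_0=\theta$ and $\theta_{j+1}=\theta_ja-a\theta_j$. Taking the commutator of $\nu\theta$ with $a$ a total of $j+1$ times gives
$$\nu\,\theta_{j+1}+(j+1)\,\nu(a)\,\theta_j=0 .$$
Since $\theta_j=0$ for large $j$, descending induction yields $\theta=0$. So $\fp$ contains all the $s_\xi$, and these generate the ideal of the zero section.

Second, it follows that $\cT^\circ$ is a vector bundle with a flat connection. Its $D_V$-linear endomorphisms therefore form a finite-dimensional space. For $u\in\cT^\circ$ the differential operator $p\mapsto\rho(p)u$ then has finite-dimensional image, and it vanishes by Lemma~\ref{lem:indep}.

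Finally, let $j:\bA^n\setminus\partial O\to\bA^n$ be the open embedding. The first step applies to every choice of $V$, so $j^*\cT$ is holonomic. The image of $\cT\to j_*j^*\cT$ is holonomic by (D4), so all its $H_i$ are finite-dimensional. The kernel is a bimodule supported on $\partial O$, and Lemma~\ref{lem:small} applies to it.
\end{proof}

\subsection{Elementary modules}

\begin{lemma}\label{lem:embed}
Every bimodule $\cT$ supported on $Y$ has a sub-bimodule $\cT'$ of the same rank which admits a map $\cT'\to\sD(E)$ with kernel of rank zero. Here $E$ is a tensor module which is a torsion-free $\cO(Y)$-module.
\end{lemma}
\begin{proof}
We may assume that the support of $\cT$ is $Y$. Take $\cT'=\sD(F)/\cK$, the image of the map in Lemma~\ref{lem:lattice}. By (D1) there are differential operators $\psi_1,\ldots,\psi_s:F_V\to\cO(V)$ which kill $\cK^\circ$ and induce a map $\cT'^\circ\to D_V^s$ with torsion kernel. By (D2) they kill $\cK$. Hence they vanish on the $\fg$-submodule $W=\sum_{\kappa\in\cK}\kappa(\tA)$ of $F$.

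Let $c$ bound their orders. Let $E$ be the quotient of
$$\bigl(\cO(Y)\otimes F\bigr)\big/\bigl(I_\Delta^{c+1}(\cO(Y)\otimes F)+\cO(Y)\otimes W\bigr)$$
by its torsion, where $\cO(Y)$ acts on the first factor. The torsion is $\fg$-stable, so $E$ is a tensor module by Lemma~\ref{lem:tensor}. The map $\delta:F\to E$, $u\mapsto1\otimes u$, is a $\fg$-equivariant differential operator that kills $W$. It therefore induces a map of bimodules $\cT'\to\sD(E)$. Each $\psi_l$ is the composition of $\delta$ with an $\cO(Y)$-linear map $E\to\cO(V)$, so the kernel has rank zero.
\end{proof}

Let $\cT''\subset\sD(E)$ be the image of $\cT'$. It has the same rank as $\cT$, and by Lemma~\ref{lem:rank0} the modules $H_i(\cT)$ and $H_i(\cT'')$ are isomorphic modulo $\sC_{m-1}$. In the next two proofs we may therefore assume that $\cT\subset\sD(E)$.

\begin{lemma}\label{lem:Tor}
If a bimodule $\cT$ is supported on $Y$, then $H_i(\cT)\in\sC_{m-1}$ for all $i\geq1$.
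\end{lemma}
\begin{proof}
For $\cT\subset\sD(E)$ and $i\geq1$, formula~\eqref{eq:acyclic} gives $H_i(\cT)\simeq H_{i+1}(\sD(E)/\cT)$. Since $H_i=0$ for $i>n$, the claim follows by descending induction on $i$.
\end{proof}

\begin{definition}\label{def:elem}
Let $F$ and $E$ be tensor modules over $\cO(Y)$, with $E$ torsion-free, and let $\delta:F\to E$ be a $\fg$-equivariant differential operator. The $\fg$-module $\delta(F)$ is an \emph{elementary module on $O$} if
$$\delta\circ\Diff(\cO(V),F_V)\subset\Diff(\cO(V),E_V)$$
is a simple module over $U(\fg)\otimes D_V^{\mathrm{op}}$.
\end{definition}

An elementary module need not be an $A$-module. For instance, the exact $1$-forms are elementary over $\Vect(X)$.

\begin{proposition}\label{prp:elem}
For $m\ge1$, the Serre class $\sC_m$ is generated by $\sC_{m-1}$ and the elementary modules on the orbits of dimension $m$.
\end{proposition}
\begin{proof}
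Let $\sC'\subset\sC_m$ be the class they generate. A tensor module is killed by a product of ideals of components of its support, and these components are closures of orbits. So it suffices to treat tensor modules over $\cO(Y)$. By~\eqref{eq:acyclic}, it is enough to prove that $H_0(\cT)\in\sC'$ for every bimodule $\cT$ supported on $Y$. We use induction on the rank, the case of rank zero being Lemma~\ref{lem:rank0}.

Assume that $0\ne\cT\subset\sD(E)$ with $E$ torsion-free. Then $\cT^\circ$ is a torsion-free $D_V$-module. Choose a nonzero $\fg$-stable submodule $\mathcal U\subset\cT^\circ$ of least rank. An element of $\fg$ that is nonzero as a vector field on $V$ has a nonzero scalar symbol, so it acts injectively on $\sD(E)^\circ$. Hence $\fg\,\mathcal U\neq0$. If $\mathcal U'\subset\mathcal U$ is a nonzero $\fg$-stable submodule, then $\mathcal U/\mathcal U'$ has rank zero, and Lemma~\ref{lem:rank0} gives $\fg\,\mathcal U\subset\mathcal U'$. Thus $\fg\,\mathcal U$ is simple.

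Choose a sub-bimodule $\mathcal S\subset\cT$ with $\mathcal S^\circ=\fg\,\mathcal U$. By Lemma~\ref{lem:lattice} we may shrink it so that it is generated by a tensor module $F\subset\mathcal S$ over $\cO(Y)$. The map $\delta:F\to E$, $u\mapsto u(1)$, is an equivariant differential operator, and $\mathcal S=\delta\circ\sD(F)$. So $\delta(F)$ is elementary. We have an exact sequence
$$0\to H_1(\sD(E)/\mathcal S)\to H_0(\mathcal S)\to\delta(F)\to0,$$
and hence $H_0(\mathcal S)\in\sC'$ by Lemma~\ref{lem:Tor}. The rank of $\cT/\mathcal S$ is smaller than that of $\cT$, which completes the induction.
\end{proof}

\section{Noetherianity of tensor products}\label{sec:main}

\subsection{The PBW bound and the strategy of the proof}
Following~\cite{FKK}, we say that an $\fh$-module has \emph{property $\cP_r$} if each of its submodules $N$ equals $\cF^rU(\fh)\cdot S$ for a finite set $S\subset N$. This property implies Noetherianity and $\cP_{r+1}$. It passes to subquotients and extensions, and it holds over $\fh$ as soon as it holds over a subalgebra of $\fh$ \cite[Lemma~2.2]{FKK}.

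\begin{theorem}\label{thm:main}
Let $\fg$ be a local Lie algebra with finitely many orbits. Then a tensor product of $r$ tensor modules has property $\cP_r$ over every subalgebra $\fh\subset\fg$ of finite codimension.
\end{theorem}

We may extend the ground field. Indeed, if $N\otimes\Bbbk'=\cF^rU(\fh\otimes\Bbbk')\cdot S'$, then $N=\cF^rU(\fh)\cdot S$ for any $S\subset N$ whose $\Bbbk'$-span contains $S'$. So in this section $\Bbbk$ is algebraically closed and uncountable.

The proof is an induction on the sum of the dimensions of the supports. Proposition~\ref{prp:elem} reduces it to a submodule $N$ of a product $M$ of elementary modules, which we treat in three steps.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Operators of PBW degree $r$.} We construct $J\subset\cF^rU(\fh)$ such that $JN$ is a submodule and $JN=JS$ for a finite set $S\subset N$.
\item \emph{A generic complement.} We find a submodule $K\subset M$ such that $N\cap K$ is small and $JN+K$ fills $M$ at the generic point.
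\item \emph{The Artin--Rees lemma.} What remains is supported on the diagonals, on the boundaries of orbits and over finitely many points of $X$. There the induction hypothesis applies.
\end{enumerate}

We fix the following notation. For $i\in[r]=\{1,\ldots,r\}$ let $M_i=\delta_i(F_i)\subset E_i$ be an elementary module on an orbit $O_i$ of positive dimension. Let $Y_i$ be the closure of $O_i$ and $V_i$ the chosen open subset, which depends only on the orbit. Put
$$M=\bigotimes_iM_i,\quad E=\bigotimes_iE_i,\quad F=\bigotimes_iF_i,\quad\delta=\bigotimes_i\delta_i,\quad Y=\prod_iY_i,\quad V=\prod_iV_i .$$
Thus $M=\delta(F)$, and $E$ embeds in a free $\cO(Y)$-module. Let $I\subset A^{\otimes r}$ be the prime ideal of $Y$. We write $a^{(i)}$ and $\xi^{(i)}$ for $a\in A$ and $\xi\in\fg$ placed in the $i$-th factor. A map $\iota:[r]\to[r]$ defines an endomorphism $a^{(j)}\mapsto a^{(\iota(j))}$ of $A^{\otimes r}$, also denoted by $\iota$. Let $\Gamma$ be the group of permutations $\sigma$ with $Y_{\sigma(i)}=Y_i$ for all $i$. Finally, with $E_i^\fg$ the space of invariants, put
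$$E_0=\sum_iE_1\otimes\ldots\otimes E_i^{\fg}\otimes\ldots\otimes E_r .$$

\subsection{Operators of PBW degree $r$}
Define $\Psi:P^{\otimes r}\to U(\fg)$ by $\Psi(p_1\otimes\ldots\otimes p_r)=\rho(p_1)\cdots\rho(p_r)$. The element $\Psi(G)$ acts on $E$ as $\sum_{\iota:[r]\to[r]}\Op_\iota(G)$, where
$$\Op_\iota(p_1\otimes\ldots\otimes p_r)=\rho(p_1)^{(\iota(1))}\cdots\rho(p_r)^{(\iota(r))}.$$
By Lemma~\ref{lem:tensor}(a) there is a number $c$ such that, for all $\iota$ and all $v\in E$, the map $G\mapsto\Op_\iota(G)v$ is a differential operator along $\iota$ of order at most $c$. Put
$$\fb=\prod_{\iota\notin\Gamma}\iota^{-1}(I).$$
This ideal is stable under the diagonal action of $\fg$, since that action commutes with every $\iota$. For $\iota\notin\Gamma$ the zero set of $\iota^{-1}(I)$ either lies in a diagonal or is a permuted product different from $Y$. In both cases it does not contain $Y$, so $\fb\not\subset I$. By~\eqref{eq:order},
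\begin{equation}\label{eq:kill}
\Op_\iota(G)=0\qquad\text{for }\iota\notin\Gamma,\ G\in\fb^{c+1}P^{\otimes r}.
\end{equation}

To obtain elements of $U(\fh)$, consider $\fh_1=\{\xi\in\fh\mid[\xi,\fg]\subset\fh\}$. It is the kernel of the action of $\fh$ on $\fg/\fh$, so it is an ideal of finite codimension in $\fh$. Put $q=c+r+1$, and let $J$ be the span of the elements $\Psi(\Xi G)$, where
$$G\in\fb^qP^{\otimes r},\qquad\Xi=\xi_1^{(1)}\cdots\xi_r^{(r)},\qquad\xi_1,\ldots,\xi_r\in\fh_1 .$$
The Leibniz rule gives $\Xi G\in\fb^{c+1}P^{\otimes r}$. So for $v\in E$ and $f\in A^{\otimes r}$, formula~\eqref{eq:kill} gives
\begin{equation}\label{eq:phi}
\phi(f):=\Psi(\Xi(fG))\,v=\sum_{\sigma\in\Gamma}\phi_\sigma(f),\qquad\phi_\sigma(f)=\Op_\sigma(\Xi(fG))\,v .
\end{equation}
Each $\phi_\sigma$ is a differential operator along $\sigma$, and the image of $\phi$ lies in $Jv$.

\begin{lemma}\label{lem:J}
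We have $J\subset\cF^rU(\fh)$. For every $\fh$-submodule $N\subset M$, the space $JN$ is an $\fh$-submodule, and $JN=JS$ for a finite set $S\subset N$.
\end{lemma}
\begin{proof}
The first claim follows from
$$\Psi(\Xi(p_1\otimes\ldots\otimes p_r))=[\xi_1,\rho(p_1)]\cdots[\xi_r,\rho(p_r)].$$
The map $\Psi$ is equivariant, and both $\fh_1$ and $\fb$ are $\fh$-stable. Hence $[\fh,J]\subset J$, and $JN$ is a submodule.

The algebra $R=(A^{\otimes r})^\Gamma$ is finitely generated, and $A^{\otimes r}$ and $E$ are finite $R$-modules. Write $R$ as a quotient of a polynomial ring $R'$. The maps $\phi$ in~\eqref{eq:phi} are differential operators of $R'$-modules. So each $Jv$ is a sum of images of differential operators $R'\to E$. Take all these operators, for all $v\in N$. Since $\Diff(R',E)$ is a Noetherian module over the Weyl algebra of $R'$, finitely many of them generate the same submodule as the whole family. The images of these finitely many operators span $JN$.
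\end{proof}

\begin{lemma}\label{lem:nonzero}
If $v\in E\setminus E_0$, then $\Xi$ and $G$ can be chosen so that all the operators $\phi_\sigma$ vanish on $I$ and at least one of them is nonzero.
\end{lemma}
\begin{proof}
The common kernel of the operators $\eta_1^{(1)}\cdots\eta_r^{(r)}$ with $\eta_i\in\fg$ is $E_0$. So the differential operator $\theta(G)=\Op_{\mathrm{id}}(G)v$ is nonzero. By~\eqref{eq:order} there is a largest $e$ with $\theta(I^eP^{\otimes r})\ne0$. Then $\theta$ induces a nonzero differential operator of $\cO(Y)$-modules
$$Q=I^eP^{\otimes r}/I^{e+1}P^{\otimes r}\longrightarrow E .$$
It stays nonzero at the generic point of $Y$, because $E$ is torsion-free.

By Lemma~\ref{lem:interp} we can choose $\xi_i\in\fh_1$ nonzero on $Y_i$. Choose also $g\in\fb^q\setminus I$. Then $\Xi\circ g$ acts on $Q$ with a nonzero scalar principal symbol. Multiplying symbols at the generic point, we get $\theta\circ\Xi\circ g\neq0$. Hence $\phi_{\mathrm{id}}\ne0$ for some $G\in\fb^qP^{\otimes r}$.

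Now let $e'$ be the largest number such that some $\phi_\sigma$ is nonzero on $I^{e'}$, and pick $f\in I^{e'}$ with $\phi_\sigma(f)\ne0$. Replacing $G$ by $fG$ gives the required operators.
\end{proof}

\subsection{A generic complement}
Put $B=\cO(V)$ and $\cE=\Diff(B,E_V)$. Let $\cM=\delta\circ\Diff(B,F_V)\subset\cE$. This is the tensor product of the simple modules of Definition~\ref{def:elem}. The operators~\eqref{eq:phi} involve permutations, so we pass to
$$\widetilde D=D_V\rtimes\Gamma,\qquad\widetilde\cE=\cE\otimes_{D_V}\widetilde D=\bigoplus_{\sigma\in\Gamma}\cE\sigma,\qquad\widetilde\cM=\bigoplus_{\sigma\in\Gamma}\cM\sigma .$$
Elements of $\widetilde\cE$ define maps $B\to E_V$, and $\widetilde\cE\otimes_{\widetilde D}B=E_V$. For $\xi\in\fg$, $\chi\in\cE$ and $j\in[r]$ put
$$\xi^{[j]}(\chi\sigma)=\bigl(\xi^{(\sigma(j))}\chi\bigr)\sigma .$$
These are $r$ commuting $D_V$-linear actions of $\fg$ on $\widetilde\cE$. Right multiplication by $\Gamma$ permutes them, and their sum is composition with the diagonal action. By~\eqref{eq:left}, for each $x\in\widetilde\cE$ the map $p\mapsto\rho(p)^{[j]}x$ is a differential operator along $A\to B$, $a\mapsto a^{(j)}$, where $B$ acts on the right.

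Call a $\widetilde D$-submodule of $\widetilde\cE$ \emph{admissible} if it is stable under all $\xi^{[j]}$.

\begin{lemma}\label{lem:ss}
Every admissible submodule of $\widetilde\cM$ has an admissible complement in $\widetilde\cM$.
\end{lemma}
\begin{proof}
The tensor factors of $\cM$ are simple modules of countable dimension over an uncountable algebraically closed field. By Dixmier's form of Schur's lemma, their endomorphisms are scalars. The density theorem then shows that $\cM$ is simple over $\mathcal R=U(\fg)^{\otimes r}\otimes D_V^{\mathrm{op}}$. The group $\Gamma$ normalizes the action of $\mathcal R$, so all the $\cM\sigma$ are simple and $\widetilde\cM$ is semisimple over $\mathcal R$. Choose an $\mathcal R$-linear projection onto the given submodule and average it over $\Gamma$.
\end{proof}

For $\cK\subset\widetilde\cE$ let $\cK(B)\subset E_V$ be the sum of the images of the elements of $\cK$.

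\begin{lemma}\label{lem:image}
Let $\cK\subset\widetilde\cE$ be a $\widetilde D$-submodule, and let $0\ne\phi\in\widetilde\cE$ satisfy $\phi(\cO(Y))\subset\cK(B)$. Then $\phi D_V\cap\cK\ne0$.
\end{lemma}
\begin{proof}
Suppose that the intersection is zero. Since $\widetilde\cE$ is torsion-free over $D_V$, the class of $\phi$ in $\widetilde\cE/\cK$ is not a torsion element. By (D1) there is a $D_V$-linear map $\psi_0:\widetilde\cE\to D_V$ with $\psi_0(\cK)=0$ and $\psi_0(\phi)\neq0$. The map
$$\psi:\widetilde\cE\to\widetilde D,\qquad\psi(x)=\sum_{\sigma\in\Gamma}\psi_0(x\sigma^{-1})\,\sigma,$$
is $\widetilde D$-linear, kills $\cK$, and does not kill $\phi$. Tensoring with $B$ gives a linear map $\bar\psi:E_V\to B$ with $\bar\psi(x(f))=\psi(x)(f)$. It vanishes on $\cK(B)$. So the nonzero element $\psi(\phi)\in\widetilde D$ annihilates $\cO(Y)$. This contradicts Lemma~\ref{lem:indep}, applied to the homomorphisms $\sigma:\cO(Y)\to B$.
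\end{proof}

\begin{proposition}\label{prp:compl}
For every $\fh$-submodule $N\subset M$ there are a $\fg$-submodule $K\subset M$ and an $\fh$-stable $\cO(Y)$-submodule $F'\subset F$ such that $F/F'$ is a torsion $\cO(Y)$-module and
$$N\cap K\subset E_0,\qquad\delta(F')\subset JN+K .$$
\end{proposition}
\begin{proof}
Put
$$\cN=\bigl\{x\in\widetilde\cE\bigm|x(g\,\cO(Y))\subset JN\text{ for some }0\ne g\in\cO(Y)\bigr\}.$$

First, we show that $\cN$ is admissible. An element $d\in D_V$ maps $\cO(Y)$ into a finitely generated $\cO(Y)$-submodule of $B$. So by~\eqref{eq:order}, for each $g\ne0$ there is $g'\neq0$ with $d(g'\cO(Y))\subset g\,\cO(Y)$. It follows that $\cN$ is a $\widetilde D$-submodule. By the definition of $\cN$, the right $B$-module $\widetilde\cE/\cN$ is torsion-free. For $x\in\cN$ consider the operators
$$\beta_j:P\to\widetilde\cE/\cN,\qquad\beta_j(p)=\rho(p)^{[j]}x .$$
They are differential along the distinct homomorphisms $a\mapsto a^{(j)}$. Since $JN$ is $\fh$-stable, their sum vanishes on the subspace $\rho^{-1}(\fh)$, which has finite codimension. By Lemma~\ref{lem:indep} all $\beta_j$ are zero, as required.

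Second, let $\cK$ be an admissible complement to $\cN\cap\widetilde\cM$ in $\widetilde\cM$. Then $\cK(B)$ and $K=M\cap\cK(B)$ are $\fg$-modules. Suppose that $v\in N\cap K$ does not lie in $E_0$. The operators $\phi_\sigma$ of Lemma~\ref{lem:nonzero} factor through $\cO(Y)$ and extend to $B$. They give a nonzero $\phi\in\widetilde\cE$ with
$$\phi(\cO(Y))\subset Jv\subset JN\cap\cK(B).$$
Thus $\phi\in\cN$, and Lemma~\ref{lem:image} yields $\cN\cap\cK\neq0$. This is a contradiction, so $N\cap K\subset E_0$.

Finally, let $F'$ be the largest $\cO(Y)$-submodule of $F$ contained in $\delta^{-1}(JN+K)$. It is $\fh$-stable because $f\,\xi u=\xi(fu)-\xi(f)u$. For $u\in F$ the operator $f\mapsto\delta(fu)$ belongs to $\cM$. Write it as $x+\kappa$ with $x\in\cN$ and $\kappa\in\cK$, and choose $g\neq0$ with $x(g\,\cO(Y))\subset JN$. For $f\in g\,\cO(Y)$ we get
$$\kappa(f)=\delta(fu)-x(f)\in M\cap\cK(B)=K .$$
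Hence $gu\in F'$, and $F/F'$ is a torsion module.
\end{proof}

\subsection{The Artin--Rees lemma and the end of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on the sum $d$ of the dimensions of the supports of the factors, for all $r$ and $\fh$ at once. A finite-dimensional factor can always be discarded, by passing to the subalgebra of finite codimension that acts on it by zero. This settles the case $d=0$, and lets us assume that all supports have positive dimension.

Apply Proposition~\ref{prp:elem} to each factor. An elementary module on $O$ is a quotient of a tensor module supported on $\overline O$. So the induction hypothesis covers all the resulting products except those of the form $M=M_1\otimes\ldots\otimes M_r$ with elementary $M_i$ and $\dim Y=d$. Let $N\subset M$ be an $\fh$-submodule, and take $K$ and $F'$ from Proposition~\ref{prp:compl}.

First, $E_0$ has property $\cP_r$. By the induction hypothesis it suffices to check that each $E_i^\fg$ is finite-dimensional. Take a shortest linear relation between invariants over the field $\Bbbk(Y_i)$, with one coefficient equal to $1$. Applying $\fg$ shows that all its coefficients are invariant, hence constant. So the dimension of $E_i^\fg$ is at most the rank of $E_i$.

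Second, $F/F'$ has property $\cP_r$. Its annihilator in $\cO(Y)$ is a nonzero $\fh$-stable ideal. Let $\Sigma$ be the finite set given by Lemma~\ref{lem:interp} for $\fh$. By~\eqref{eq:trans}, the support of $F/F'$ contains no point $(x_1,\ldots,x_r)$ with distinct $x_i\in O_i\setminus\Sigma$. Hence $\fc_1\cdots\fc_sF\subset F'$, where each $\fc_l\subset A^{\otimes r}$ is one of the following ideals:
\begin{itemize}[itemsep=0pt, topsep=2pt]
\item the ideal $I_\Delta$ in two of the factors;
\item the ideal of $\partial O_i$ in the $i$-th factor;
\item the ideal of a point of $\Sigma$ in one of the factors.
\end{itemize}
All of them are stable under the subalgebra $\fh'\subset\fh$ of elements vanishing on $\Sigma$, which has finite codimension. Applying the Artin--Rees lemma $s$ times gives $\bigcap_l\fc_l^eF\subset\fc_1\cdots\fc_sF$ for large $e$. So $F/F'$ is an $\fh'$-subquotient of $\bigoplus_lF/\fc_l^eF$.

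In the first case, $F/\fc_l^eF$ is a product of $r-1$ tensor modules by Lemma~\ref{lem:tensor}(b), with two factors $F_i,F_j$ merged into one supported on $Y_i\cap Y_j$. In the second case, $F_i$ is replaced by a tensor module supported on $\partial O_i$. In the third case, one factor is replaced by a finite-dimensional $\fh'$-module, which we discard. Each time $d$ decreases and $r$ does not increase, so the induction hypothesis applies.

Finally, consider the exact sequence of $\fh$-modules
$$N\cap K\longrightarrow N/JN\longrightarrow M/(JN+K).$$
The left term is a submodule of $E_0$, and the right term is a quotient of $F/F'$. Hence $N/JN$ has property $\cP_r$, and $N=\cF^rU(\fh)\cdot S'+JN$ for a finite set $S'\subset N$. With $S$ from Lemma~\ref{lem:J}, we obtain $N=\cF^rU(\fh)\cdot(S\cup S')$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

\subsection{The PBW degree}

\begin{proposition}\label{prp:sharp}
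A tensor product of $r\geq1$ infinite-dimensional modules $E_1,\ldots,E_r$ over a Lie algebra $\fh$ never has property $\cP_{r-1}$.
\end{proposition}
\begin{proof}
A finite set $S$ lies in $\bigotimes_iW_i$ for some finite-dimensional subspaces $W_i\subset E_i$. A product of at most $r-1$ elements of $\fh$ acts by a sum of operators, each of which leaves some factor untouched. So $\cF^{r-1}U(\fh)\cdot S$ maps to zero in $\bigotimes_i(E_i/W_i)\neq0$.
\end{proof}

\subsection{The number of orbits}

\begin{theorem}\label{thm:converse}
Let $\Bbbk$ be algebraically closed and uncountable. If a local Lie algebra $\fg$ does not have finitely many orbits, then some tensor module has an infinite-dimensional space of coinvariants. In particular, it is not finitely generated over $\fg$.
\end{theorem}
\begin{proof}
First, there is an invariant irreducible closed subvariety $Y$ such that $k=\dim\fg(y)$ is smaller than $\dim Y$ for generic $y\in Y$. To see this, let $Z$ be an invariant closed subset. Let $Z'\subset Z$ be the set of points where $Z$ is singular or $\fg$ does not span its tangent space. The set $Z'$ is closed and invariant: the singular locus is invariant by~\cite{Se}, and the determinants $\det(\xi_i(a_j))$ of any fixed size generate a $\fg$-stable ideal. The complement $Z\setminus Z'$ is a finite disjoint union of orbits. If no such $Y$ existed, $Z'$ would always be nowhere dense in $Z$, and iteration would decompose $X$ into finitely many orbits.

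Second, we construct a non-holonomic module. Let $\Theta\subset\Der\cO(Y)$ be the $\cO(Y)$-submodule generated by $\fg$. By Lemma~\ref{lem:tensor}, $E=\Hom_A(\Lambda^k\Theta,\cO(Y))$ is a tensor module. Put $\cT=\sD(E)/\fg\,\sD(E)$. On a small smooth open subset $V\subset Y$, the module $\Theta$ defines a foliation, and $E_V$ consists of the leafwise forms of top degree. By Cartan's formula, $\xi$ acts on $E_V$ as contraction with $\xi$ followed by the leafwise differential. So the $D_V$-module attached to $\cT$ by (D2) maps onto the top cohomology of the leafwise de Rham complex $\Lambda^\bullet\Theta_V^*\otimes_{\cO(V)}D_V$. The associated graded complex is the Koszul complex of $\Theta_V\subset\cO(T^*V)$. Hence this cohomology has as its characteristic variety the conormal bundle of the foliation, of dimension $2\dim Y-k>\dim Y$. Thus $\cT$ is not holonomic.

Third, we restrict $\cT$ to a commutative subalgebra of $D$. For the Bernstein filtration, the support of $\gr\cT$ has a component $C\subset\Bbbk^{2n}$ of dimension greater than $n$. A subspace of dimension at least $n$ in a symplectic space of dimension $2n$ is transversal to a generic Lagrangian subspace. Apply this to the tangent space at a smooth point of $C$. We obtain a symmetric matrix $(q_{ij})$ such that the symbols of the commuting operators $\ell_i=\partial_i-\sum_jq_{ij}t_j$ are algebraically independent on $C$. Since $\dim C>n$, the module $\gr\cT$ has infinite rank over $\Bbbk[\ell_1,\ldots,\ell_n]$, and therefore so does $\cT$.

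Finally, write $\cT$ as the union of a chain of finitely generated $\Bbbk[\ell_1,\ldots,\ell_n]$-modules $0=\cT_0\subset\cT_1\subset\ldots$. As $\Bbbk$ is uncountable, there is a point $(c_1,\ldots,c_n)$ at which all $\cT_{j+1}/\cT_j$ are locally free. The fibre $\cT/\sum_i\cT(\ell_i-c_i)$ is then infinite-dimensional. Put $g=\frac12\sum q_{ij}t_it_j+\sum c_it_i$. This fibre equals $\cT\otimes_D\tA e^g$, which is the space of coinvariants of $\sD(E)\otimes_D\tA e^g$. By~\eqref{eq:left}, the latter is the $A$-module $E$ with the action $\xi+\xi(g)$, and this is a tensor module.
\end{proof}

\begin{remark}
Tensor products in Theorem~\ref{thm:main} cannot be replaced by arbitrary equivariant coherent sheaves on $X^r$. Let $\Vect(\bA^1)$ act diagonally on $\Bbbk[z_1,z_2]\,e^{z_1z_2}dz_2$. The quotient by the image of $\partial/\partial z_2$ is the span of the delta function at $z_1=0$ and its derivatives. This quotient is infinite-dimensional, and the vector fields vanishing at the origin act on it locally finitely. So it is not finitely generated over that subalgebra.
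\end{remark}

\section{Applications}\label{sec:app}

\subsection{The conjecture of Feigin, Kanel-Belov and Khoroshkin}

\begin{theorem}\label{thm:hom}
Let $\fg$ be a local Lie algebra with finitely many orbits, and let $\fh\subset\fg$ be a subalgebra of finite codimension. If $N$ is an $\fh$-subquotient of a tensor product of tensor modules, then $\dim H_p(\fh;N)<\infty$ for all $p$. This includes the empty product $N=\Bbbk$.
\end{theorem}
\begin{proof}
We argue as in~\cite{FKK}. The space of chains $\Lambda^p\fh\otimes N$ is a subquotient of $P^{\otimes p}\otimes N$, so it is a Noetherian $\fh$-module by Theorem~\ref{thm:main}. Its subquotient $H_p(\fh;N)$ is finitely generated, and $\fh$ acts on it trivially.
\end{proof}

\begin{corollary}\label{cor:conj}
Theorem~\ref{A} holds.
\end{corollary}
\begin{proof}
The orbits of $\Vect(X)$ are the connected components of $X$ over $\overline\Bbbk$. Apply Theorems~\ref{thm:main} and~\ref{thm:hom} and Proposition~\ref{prp:sharp}.
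\end{proof}

The same theorems apply to $\Der(A)$ when $X$ has isolated singularities, and to the vector fields tangent to a normal crossing divisor. They also apply to a Poisson algebra $A$ with finitely many symplectic leaves, so all the Lie algebra homology groups of such an $A$ are finite-dimensional. For $H_1=A/\{A,A\}$ this is the theorem of Etingof and Schedler~\cite{ES1}.

\subsection{Gelfand's conjecture for the Cartan series}

\begin{corollary}\label{cor:cartan}
Theorem~\ref{C} holds.
\end{corollary}
\begin{proof}
Let $\fg$ be the Lie algebra of all, divergence-free ($n\geq2$), Hamiltonian or contact polynomial vector fields on $\bA^n$. Closed forms of positive degree on $\bA^n$ are exact, so $\fg$ is local by Example~\ref{ex}. It has a single orbit. It carries a grading $\fg=\bigoplus_{j\geq-2}\fg_j$ with finite-dimensional components, and the corresponding formal algebra is $\prod_j\fg_j$.

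An open subalgebra $\widehat\fh$ inherits a decreasing filtration, and $\gr\widehat\fh$ is a subalgebra of finite codimension in $\fg$. The continuous cochains of $\widehat\fh$ carry an increasing filtration which is exhaustive and bounded below. The associated graded complex is the graded dual of the chain complex of $\gr\widehat\fh$. Hence
$$\dim H_c^p(\widehat\fh;\Bbbk)\le\dim H_p(\gr\widehat\fh;\Bbbk),$$
and the right side is finite by Theorem~\ref{thm:hom}.
\end{proof}

\subsection{Finite presentation}
A Lie algebra is of \emph{type $FP_\infty$} if its trivial module has a resolution by free modules of finite rank.

\begin{theorem}\label{thm:FP}
Let $\Bbbk$ be algebraically closed and let $X$ be a smooth affine variety. Every subalgebra $\fh\subset\Vect(X)$ of finite codimension is finitely presented and of type $FP_\infty$.
\end{theorem}
\begin{proof}
Assume that $\dim X\geq1$, and put $\fg=\Vect(X)$. We use the filtration of Bouaziz~\cite{Bo}. By resolution of singularities, there is a smooth projective variety $\overline X\supset X$ whose boundary is a simple normal crossing divisor and is the support of an ample effective divisor $H$. Let $\mathcal L$ be the sheaf of vector fields tangent to the boundary. For $j\geq0$ put
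$$A_{\le j}=H^0(\overline X,\cO(jH)),\qquad\fg_{\le j}=H^0(\overline X,\mathcal L(jH)),$$
and let both be zero for $j<0$. These are exhaustive filtrations by finite-dimensional spaces, compatible with the products, the bracket and the action. Since $H$ is ample, $\gr A$ is a finitely generated algebra and $\gr\fg$ is a finitely generated module over it. Thus $\gr\fg$ is a Lie algebroid on the cone $\Spec\gr A$ over $H$, and it is local.

First, we find its orbits. Let $z_1^{a_1}\cdots z_l^{a_l}$, with all $a_i>0$, be an equation of $H$ in \'etale coordinates near a boundary point. Over this chart, the cone without its vertex is $H\times\mathbb G_m$. The coordinate $s$ on $\mathbb G_m$ is the class of $z_1^{-a_1}\cdots z_l^{-a_l}$ in degree one. The local generators of $\mathcal L$ act by
$$z_i\partial_{z_i}-a_i\,s\,\partial_s\quad(i\le l),\qquad\partial_{z_i}\quad(i>l).$$
At the points with $z_1=\ldots=z_l=0$, their values span the tangent space to the preimage of that stratum. So the orbits are the vertex and the preimages of the finitely many strata of the boundary.

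Second, give $\fh$ the induced filtration, and let $\mathfrak n$ be the part of $\gr\fh$ of positive degree. It has finite codimension in $\gr\fg$, so all $H_p(\mathfrak n;\Bbbk)$ are finite-dimensional by Theorem~\ref{thm:hom}. For a positively graded Lie algebra, $H_1$ and $H_2$ count minimal generators and relations, and the minimal free resolution of $\Bbbk$ has terms $U(\mathfrak n)\otimes H_p(\mathfrak n;\Bbbk)$. Hence $\mathfrak n$ is finitely presented and of type $FP_\infty$. The algebra $\gr\fh$ is the semidirect product of $\mathfrak n$ and a finite-dimensional Lie algebra. So it has a finite homogeneous presentation, and $\Bbbk$ has a resolution by graded free $U(\gr\fh)$-modules of finite rank (see~\cite[Lemma~2]{Ma}).

Finally, we return to $\fh$. Lift homogeneous generators of $\gr\fh$ to $\fh$, and let $\mathfrak f$ be the free Lie algebra on them, with the corresponding grading. Induction on the degree shows that $\mathfrak f_{\le j}\to\fh_{\le j}$ is surjective for all $j$. So each defining relation of $\gr\fh$ is the leading term of a relation of $\fh$, and by the same induction these finitely many relations define $\fh$. Moreover, $\gr U(\fh)=U(\gr\fh)$ by the PBW theorem. The graded free resolution therefore lifts to a free resolution of $\Bbbk$ over $U(\fh)$ with the same ranks~\cite[\S7.6]{MR}.
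\end{proof}

\begin{thebibliography}{99}

\bibitem{BDK} B.~Bakalov, A.~D'Andrea, V.~Kac, \emph{Theory of finite pseudoalgebras}, Adv. Math. 162 (2001), 1--140.

\bibitem{BD} A.~Beilinson, V.~Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications 51, 2004.

\bibitem{Bo} E.~Bouaziz, \emph{Symbols at infinity and Lie algebras of vector fields}, arXiv:2609.25973.

\bibitem{ES1} P.~Etingof, T.~Schedler, \emph{Poisson traces and $D$-modules on Poisson varieties}, with an appendix by I.~Losev, Geom. Funct. Anal. 20 (2010); arXiv:0908.3868.

\bibitem{ES2} P.~Etingof, T.~Schedler, \emph{Coinvariants of Lie algebras of vector fields on algebraic varieties}, arXiv:1211.1883.

\bibitem{FKK} B.~Feigin, A.~Kanel-Belov, A.~Khoroshkin, \emph{On Noetherianity of tensor modules and homology of subalgebras of vector fields}, arXiv:2211.08510 (revised 2026).

\bibitem{Fu85} D.~B.~Fuchs, \emph{Finite dimensionality of homologies of the Lie algebra of Hamiltonian vector fields on the plane}, Funct. Anal. Appl. 19 (1985), 305--310.

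\bibitem{Fu} D.~B.~Fuchs, \emph{Cohomology of infinite-dimensional Lie algebras}, Consultants Bureau, 1986.

\bibitem{Ga} O.~Gabber, \emph{The integrability of the characteristic variety}, Amer. J. Math. 103 (1981), 445--468.

\bibitem{Ge} I.~M.~Gelfand, \emph{The cohomology of infinite dimensional Lie algebras; some questions of integral geometry}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol.~1.

\bibitem{GKF} I.~M.~Gelfand, D.~I.~Kalinin, D.~B.~Fuchs, \emph{Cohomology of the Lie algebra of Hamiltonian formal vector fields}, Funct. Anal. Appl. 6 (1972), 193--196.

\bibitem{Gu} V.~Guillemin, \emph{Infinite dimensional primitive Lie algebras}, J. Differential Geom. 4 (1970), 257--282.

\bibitem{HK} B.~Hennion, M.~Kapranov, \emph{Gelfand--Fuchs cohomology in algebraic geometry and factorization algebras}, arXiv:1811.05032.

\bibitem{HTT} R.~Hotta, K.~Takeuchi, T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

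\bibitem{Ki} A.~A.~Kirillov, \emph{Local Lie algebras}, Russian Math. Surveys 31:4 (1976), 55--75.

\bibitem{Ma} O.~Mathieu, \emph{On simple Lie algebras of GK-dimension one}, arXiv:2612.48864.

\bibitem{MR} J.~C.~McConnell, J.~C.~Robson, \emph{Noncommutative Noetherian rings}, AMS, 2001.

\bibitem{PS} A.~Petukhov, S.~Sierra, \emph{Ideals in the enveloping algebra of the positive Witt algebra}, Algebr. Represent. Theory 23 (2020).

\bibitem{Sa} M.~Saito, \emph{Induced $D$-modules and differential complexes}, Bull. Soc. Math. France 117 (1989), 361--387.

\bibitem{SST} S.~Sam, A.~Snowden, P.~Tosteson, \emph{Polynomial representations of the Witt Lie algebra}, arXiv:2210.00399.

\bibitem{Se} A.~Seidenberg, \emph{Differential ideals in rings of finitely generated type}, Amer. J. Math. 89 (1967), 22--42.

\end{thebibliography}

\end{document}
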